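# Almost sure uniform convergence to the initial data for nonlinear Schrödinger equations at every positive regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eceizabarrena and Merino proved that the quintic NLS on $\mathbb T^2$ with Gaussian data of any positive regularity almost surely converges to its datum almost everywhere. They conjectured the same for every odd power. We prove the conjecture in every dimension and for every smooth nonlinearity. We show that the convergence is uniform and find its exact rate. The proof uses no dispersive or counting estimates. It also gives almost sure local existence, uniqueness and uniform convergence at every positive regularity on all compact homogeneous manifolds, and on $\mathbb R^d$ for the Gaussian Wiener randomization.

## 1. Introduction

Let $M$ be a compact connected homogeneous Riemannian manifold of dimension $d\ge1$, such as a flat torus or a sphere. Let $(e_k)$ be an orthonormal basis of $L^2(M)$, for the normalized volume, with $-\Delta e_k=\lambda_k^2e_k$. Let $g_k$ be independent standard complex Gaussians, with $\mathbb E|g_k|^2=1$. We study

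$$i\partial_tu+\Delta u=F(u),\qquad u(0)=f. \tag{1}$$

The model case is $F(u)=\pm|u|^{p-1}u$ with $p$ odd, and

$$f=\sum_k\langle\lambda_k\rangle^{-d/2-\alpha}g_ke_k,\qquad\alpha>0. \tag{2}$$

Almost surely, $f\in H^s$ exactly when $s<\alpha$. The nonlinear Carleson problem asks whether $u(t)\to f$ pointwise as $t\to0$.

### Known results

**Convergence.** On $\mathbb T^d$, Compaan, Lucà and Staffilani [CLS] proved almost everywhere convergence for all data in $H^s$ with $s>\max(\frac d{d+2},\frac d2-\frac2{p-1})$. For $d\geq2$ the exponent $\frac d{d+2}$ cannot be lowered for the linear flow [CGZ]. For the data (2) with arbitrary $\alpha>0$, almost sure almost everywhere convergence was known:

- in one-dimensional cases and for the cubic equation on $\mathbb T^2$ [CLS];
- for the cubic equation on $\mathbb S^2$ [MSSZZ], where convergence at every point is obtained only for $\alpha>1$;
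- for the quintic equation on $\mathbb T^2$ [EM].

The proof in [EM] rests on nonlinear smoothing. Its authors explain that it cannot reach all $\alpha>0$ if $p>5$ or $d\ge3$, and they conjecture that the result holds for every $p$.

**Existence.** On tori, Deng, Nahmod and Yue [DNY] constructed local solutions in $C_tH^{\alpha-}$ for Wick-ordered odd powers and the data (2), for all $\alpha>-\frac1{p-1}$. Their theorem does not assert pointwise bounds. Luo [L] treated non-algebraic powers slightly below the scaling-critical regularity. Burq, Camps, Sun and Tzvetkov [BCST] treated the cubic equation on $\mathbb S^2$ for $\alpha>0$.

For the cubic equation on $\mathbb R^d$, $d\ge3$, with the unit-scale Wiener randomization of [BOP], the best ranges we know are $s>\max(\frac{d-3}4,\frac{d-4}2)$ [CFU], and $s>\frac17$ when $d=4$ [S].

### New results

Smoothness of $F:\mathbb C\to\mathbb C$ is meant in the real sense. Solutions are meant in the sense of Duhamel's formula.

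**Theorem 1.** *Let $F\in C^\infty$, $F(0)=0$, and $0<\gamma<s<1$. Let $f=\sum c_kg_ke_k$ with $\sum\langle\lambda_k\rangle^{2s}|c_k|^2<\infty$. Assume either that $c_k$ depends only on $\lambda_k$, or that $M$ is a flat torus and the $e_k$ are its characters.*

*Then almost surely there are $T>0$, $K<\infty$ and a solution $u\in C([-T,T];H^s\cap C^\gamma)$ of (1) with*

$$\|u(t)-e^{it\Delta}f\|_{C^\gamma}\le K|t|. \tag{3}$$

*It is the only bounded solution, and the Galerkin approximations converge to it in $C([-T,T];C^\gamma)$. In particular, $u(t)\to f$ uniformly on $M$ as $t\to0$.*

This applies to (2) for every $\alpha>0$, every $d$ and every odd $p$, so it proves the conjecture of [EM]. The range of $\alpha$ is optimal: for $\alpha\le0$ the series (2) on $\mathbb T^d$ is almost surely not an integrable function. The solution in [EM] is also a limit of Galerkin approximations once their gauge is undone, so it agrees with ours.

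**Theorem 2 (exact rate).** *Let $f$ be given by (2) with $0<\alpha<2$, and let $u$ be the solution from Theorem 1. Almost surely,*

$$\lim_{t\to0}\frac{\|u(t)-f\|_{L^\infty}}{|t|^{\alpha/2}\sqrt{\log(1/|t|)}}=\sqrt{\frac{d\,\mathcal I}2},\qquad \mathcal I=\frac{\operatorname{Vol}M}{(2\pi)^d}\int_{\mathbb R^d}\frac{|e^{i|\xi|^2}-1|^2}{|\xi|^{d+2\alpha}}\,d\xi .$$

**Theorem 3 (Euclidean space).** *Let $d\ge1$ and let $F,\gamma,s$ be as in Theorem 1. Let $\phi\in H^s(\mathbb R^d)$, let $\psi$ be bounded and compactly supported, and put*

$$f=\sum_{k\in\mathbb Z^d}g_k\,\psi(-i\nabla-k)\phi .$$

*Then almost surely (1) has a solution $u\in C([-T,T];H^s\cap C_b^\gamma(\mathbb R^d))$ satisfying (3), for some $T>0$ and $K<\infty$. It is unique in $C_tL^2\cap L^\infty_{t,x}$, and $u(t)\to f$ uniformly on $\mathbb R^d$.*

On tori, for odd powers and the data (2), existence is due to [DNY] in a wider range than ours. What is new there is the pointwise control. To our knowledge, existence for all $s>0$ is itself new for general smooth $F$, for general coefficients $c_k$, for general homogeneous $M$, and for general $(d,p)$ on $\mathbb R^d$.

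Only finitely many derivatives of $F$ are used, so all sufficiently large real powers $p$ are covered. Small non-integer powers and non-Gaussian coefficients are not.

### Method

We bootstrap an $L^\infty$ bound on the solution and on finitely many of its derivatives with respect to the datum. Such a bound gives $L^2$-based estimates by Gronwall's inequality. The difficulty is to return from $L^2$ to $L^\infty$ without losing $d/2$ derivatives.

To do this at frequency $2^j$, we condition on the modes below $2^{\varepsilon j}$ and Taylor expand in the others. The Carbery–Wright inequality turns pathwise $L^2$ bounds on the Taylor polynomial into bounds in expectation. The symmetry of the law makes these bounds pointwise, at a cost of only $2^{C\varepsilon j}$.

Conditioning on low frequencies is an idea from [Br, DNY]. Combining stationarity with hypercontractivity is standard for explicit Gaussian polynomials. Theorem 3 uses an auxiliary fast variable, as in nonlinear geometric optics [JMR].

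## 2. A general theorem

Let $G$ be a compact connected Lie group of dimension $\nu$ acting transitively on $M$ by isometries. Put $\tau_hu(y)=u(h^{-1}y)$ for $h\in G$.

Fix $d'\ge0$ and let $\mathcal A=H^{d'+1}(\mathbb R^{d'}_x)$, with norm $|\cdot|$. For $d'=0$ this means $\mathcal A=\mathbb C$. Only Theorem 3 needs $d'>0$.

Write $L^q=L^q(M;\mathcal A)$, with norm $\|\cdot\|_q$. For integers $N\ge1$ let $\Pi_N=\mathbf 1_{[0,N]}(\sqrt{-\Delta_M})$ and $E_N=\Pi_NL^2$. Let $P_0=\Pi_1$ and $P_j=\Pi_{2^j}-\Pi_{2^{j-1}}$ for $j\geq1$. Put

$$\|u\|_{H^\sigma}=\|(1-\Delta_M-\Delta_x)^{\sigma/2}u\|_2,\qquad\|u\|_{\mathcal C^\gamma}=\sum_{j\ge0}2^{\gamma j}\|P_ju\|_\infty .$$

We make two assumptions.

**(H1)** $U(t)=e^{-itA}$, where $A$ is self-adjoint on $L^2$ and $\|Au\|_2\le C\|u\|_{H^\kappa}$ for some $\kappa\ge1$. The group $U(t)$ commutes with $G$, with the spectral projections of $\Delta_M$, and with translations in $x$.

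**(H2)** $f=\sum g_k\phi_k$, where the $\phi_k$ are $\mathcal A$-valued eigenfunctions of $\Delta_M$, finitely many for each eigenvalue, and $\sum\|\phi_k\|_{H^s}^2<\infty$. The law of $f$ is $G$-invariant.

Consider the equation

$$u(t)=U(t)\Pi_Nf-i\int_0^tU(t-t')\Pi_NF(u(t'))\,dt', \tag{4}$$

where $\Pi_\infty=\mathrm{Id}$. Its solutions with $N<\infty$ are the Galerkin approximations.

**Theorem 4.** *Assume (H1), (H2) and $0<\gamma<s<1$. There is $k_0=k_0(\nu,d,d',s,\gamma)$ with the following property. If $F\in C^{k_0}(\mathbb C;\mathbb C)$ and $F(0)=0$, then almost surely there are $T>0$, $K<\infty$ and a solution $u\in C([-T,T];H^s\cap\mathcal C^\gamma)$ of (4) with $N=\infty$ such that*

$$\|u(t)-U(t)f\|_{\mathcal C^\gamma}\le K|t|.$$

*It is the only bounded solution. The Galerkin approximations exist on $[-T,T]$ and converge to $u$ in $C([-T,T];\mathcal C^\gamma)$.*

We fix the parameters

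$$\beta=\frac{s-\gamma}5,\quad\gamma_1=\gamma+\beta,\quad\sigma=\gamma+3\beta,\quad r=\Big\lceil\frac{\nu(1+d/2)}{\beta^2}\Big\rceil,\quad m=2r,\quad k_0=2m+d'+3.$$

Note that $\sigma+\beta<s$ and $r>\nu/2$.

## 3. Preliminaries

### Deterministic tools

Bernstein's inequality states that $\|\nabla u\|_q\le CN\|u\|_q$ for $u\in E_N$ and $q\in\{2,\infty\}$. It is classical on tori and spheres and holds on every compact manifold [IO]. The $\mathcal A$-valued case follows by pairing with unit vectors when $q=\infty$, and by orthogonality when $q=2$.

It implies $\mathcal C^\gamma\subset C^\gamma(M;\mathcal A)$. It also shows that $|u|\ge\|u\|_\infty/2$ on some ball of radius $c/N$. Hence

$$\|u\|_\infty\le CN^{d/q}\|u\|_q\qquad(u\in E_N,\ q\ge1), \tag{5}$$

with $C$ independent of $q$.

Let $\xi_1,\dots,\xi_\nu$ be a basis of the Lie algebra of $G$, and let $Z_i=\frac d{d\theta}\tau_{\exp(\theta\xi_i)}|_{\theta=0}$. These vector fields commute with $\Delta_M$ and $U(t)$. After rescaling the basis,

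$$\|Z_iu\|_q\le N\|u\|_q\qquad(u\in E_N,\ q\in\{2,\infty\}). \tag{6}$$

For a word $\mu=(i_1,\dots,i_n)$ put $|\mu|=n$ and $Z^\mu=Z_{i_1}\cdots Z_{i_n}$.

By (H1) and interpolation, $U(t)$ is an isometry of $H^\varsigma$ for $0\le\varsigma\le1$, and

$$\|U(t)u-u\|_2\le C|t|^{\varsigma/\kappa}\|u\|_{H^\varsigma}. \tag{7}$$

**Lemma 5.** *Let $0<\varsigma<1$. Let $\mathbf F:\mathcal A^k\to\mathcal A^k$ be Lipschitz on bounded sets, vanish at $0$, and commute with translations in $x$. Let $N<\infty$, and let $W$ solve (4) on $[0,t_0]\subset[0,1]$ with nonlinearity $\mathbf F$ and datum $W_0$. Suppose $\|W_0\|_{H^\varsigma}\le\rho$ and $\|W(t)\|_\infty\le\rho$ on $[0,t_0]$. Then on this interval, with $C$ depending on $\rho$ and $\mathbf F$ but not on $N$:*

1. *$\|W\|_{H^\varsigma}+\|\mathbf F(W)\|_{H^\varsigma}\le C$.*
2. *$\|W(t)-W(t')\|_2\le C|t-t'|^{\varsigma/\kappa}$.*
3. *If $\tilde W$ is another such solution, with datum $\tilde W_0$ and truncation $\tilde N\le N$, then*
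$$\|W-\tilde W\|_2+\|\Pi_N\mathbf F(W)-\Pi_{\tilde N}\mathbf F(\tilde W)\|_2\le C\big(\|W_0-\tilde W_0\|_2+\mathbf 1_{\tilde N\ne N}\tilde N^{-\varsigma}\big).$$

*Proof.* The square of the $H^\varsigma$ norm is comparable to

$$\|u\|_2^2+\iint_{M\times M}\frac{|u(y)-u(y')|^2}{\operatorname{dist}(y,y')^{d+2\varsigma}}\,dy\,dy'+\int_{\mathbb R^{d'}}\frac{\|u(\cdot,\cdot+z)-u\|_2^2}{|z|^{d'+2\varsigma}}\,dz,$$

where the last term is absent if $d'=0$. Hence $\|\mathbf F(W)\|_{H^\varsigma}\le C\|W\|_{H^\varsigma}$.

Gronwall's inequality in $L^2$ gives (3) of this lemma when $\tilde N=N$. Apply this to $W$ and its translates in $x$. Since the components of $W$ lie in $E_N$, it follows that $\sup_t\|W(t)\|_{H^\varsigma}<\infty$. Gronwall's inequality in $H^\varsigma$ now gives part 1.

Part 2 follows from part 1, (7) and the equation. For part 3 in general, use $\|(\Pi_N-\Pi_{\tilde N})v\|_2\le\tilde N^{-\varsigma}\|v\|_{H^\varsigma}$ with $v=W_0$ and $v=\mathbf F(W)$, and apply Gronwall's inequality in $L^2$. ∎

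### Gaussian polynomials

Let $Q$ be a Hilbert-space-valued polynomial of degree at most $L$ in finitely many real Gaussians. We use two known inequalities:

$$(\mathbb E\|Q\|^q)^{1/q}\le q^{L/2}(\mathbb E\|Q\|^2)^{1/2}\qquad(q\ge2), \tag{8}$$

$$\mathbb P(\|Q\|\le\rho)\ge\delta\quad\Longrightarrow\quad(\mathbb E\|Q\|^2)^{1/2}\le C_L\,\delta^{-L}\rho. \tag{9}$$

The first is hypercontractivity [J, Ch. 5]. It extends from scalars to Hilbert spaces by Minkowski's inequality. The second is the Carbery–Wright inequality [CW, Theorem 8], applied to the real polynomial $\|Q\|^2$. Neither constant depends on the number of variables.

**Lemma 6.** *Let $Q_1,\dots,Q_n$ be $E_{2^j}$-valued Gaussian polynomials of degree at most $L$, with $\mathbb E|Q_i(y)|^2\le\rho^2$ for all $i$ and $y$. If $q\ge\max(2,j,\log n)$, then*

$$\big\|\max_i\|Q_i\|_\infty\big\|_{L^q(\Omega)}\le Cq^{L/2}\rho.$$

*Proof.* By (5) and (8), $\sum_i\mathbb E\|Q_i\|_\infty^q\le nC^q2^{jd}(q^{L/2}\rho)^q$. ∎

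Define

$$S_j(f)=\sup_{N}\sup_{|t|\le1}\|U(t)\Pi_NP_jf\|_\infty,\qquad\mathcal R(f)=\|f\|_{H^s}+\sum_j2^{(\sigma+\beta)j}S_j(f).$$

Note that $\mathcal R(\Pi_Nf)\le\mathcal R(f)$.

**Lemma 7.** *Under (H2),*

$$\|S_j(f)\|_{L^{j+2}(\Omega)}\le C\sqrt{j+2}\;2^{-sj}\,(\mathbb E\|P_jf\|_{H^s}^2)^{1/2}.$$

*In particular, $\mathcal R(f)<\infty$ almost surely.*

*Proof.* Only $N\le2^j$ matter. By (5) and (7), we may restrict $t$ to a grid of spacing $2^{-C'j}$, at the cost of an error $C2^{-sj}\|P_jf\|_{H^s}$. This error is controlled by (8).

Each field $U(t)\Pi_NP_jf$ has a $G$-invariant law. Its pointwise variance is therefore constant, and is at most $\mathbb E\|P_jf\|_2^2$. Apply Lemma 6 with $L=1$ and $q=C(j+2)$. ∎

The next lemma replaces constancy of the variance for polynomials that do not commute with $G$.

Let $b$ be a Gaussian vector in $E_N$ with $G$-invariant law. Let $Q:E_N\to E_N$ be a continuous real-polynomial map. Put

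$$Q^h(b)=\tau_hQ(\tau_h^{-1}b),\qquad\mathsf Z_iQ=\frac d{d\theta}Q^{\exp(\theta\xi_i)}\Big|_{\theta=0},\qquad[\![Q]\!]=(\mathbb E\|Q(b)\|_2^2)^{1/2}.$$

**Lemma 8.** *For every $\lambda\ge1$,*

$$\sup_{y\in M}\big(\mathbb E|Q(b)(y)|^2\big)^{1/2}\le C\lambda^{\nu/2}\Big([\![Q]\!]+\lambda^{-r}\max_{|\mu|\le r}[\![\mathsf Z^\mu Q]\!]\Big),$$

*where $C$ is independent of $N$, $Q$ and the law of $b$.*

*Proof.* Fix $y_0\in M$. Define the smooth map $V_Q:G\to L^2(\Omega;\mathcal A)$ by $V_Q(h)=Q^h(b)(y_0)$. Since the law of $b$ is invariant,

$$\|V_Q(h)\|^2=\mathbb E|Q(b)(h^{-1}y_0)|^2.$$

By transitivity, the left side of the claim equals $\sup_G\|V_Q\|$, and $\|V_Q\|_{L^2(G)}=[\![Q]\!]$.

Since $Q^{hh'}=(Q^{h'})^h$, the left-invariant field $\xi_i$ maps $V_Q$ to $V_{\mathsf Z_iQ}$. The claim is therefore the Sobolev inequality

$$\sup_G\|V\|\le C\big(\lambda^{\nu/2}\|V\|_{L^2(G)}+\lambda^{\nu/2-r}\|V\|_{H^r(G)}\big),\qquad r>\nu/2 .$$

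Its Hilbert-valued form follows from the scalar form by pairing with unit vectors. ∎

## 4. The a priori estimate

Fix $R\ge1$. By the standard composition estimates in $H^{d'+1}$, the map $v\mapsto F(v)$ is $C^{2m+1}$ on $\mathcal A$, with derivatives bounded on bounded sets.

In this section we replace it by $v\mapsto\chi(|v|^2)F(v)$, where $\chi\in C_c^\infty(\mathbb R)$ equals $1$ on $[0,(R+1)^2]$. We still call this map $F$. It is bounded together with its first $2m+1$ derivatives, and it commutes with translations in $x$.

For $N<\infty$, equation (4) now has a global solution $\Phi_t^N(f)$. Put

$$\Psi_t^N(f)=\Pi_NF(\Phi_t^N(f)).$$

Both maps commute with $G$. By smooth dependence on data, both are $C^{2m}$ in $f$, with derivatives bounded for $0\le t\le1$ by constants depending on $N$. We write $D^n$ for real Fréchet derivatives.

**Proposition 9.** *For each $\eta\in(0,1)$ there are $K<\infty$ and $T>0$ such that the following holds for every $N_*\in\mathbb N$. Outside an event of probability at most $\eta$, the inequality $\mathcal R(f)\le R$ implies*

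$$\|\Phi_t^N(f)\|_\infty\le R+1,\qquad\|\Phi_t^N(f)-U(t)\Pi_Nf\|_{\mathcal C^{\gamma_1}}\le Kt \tag{10}$$

*for all $N\le N_*$ and $0\le t\le T$.*

The rest of this section proves the proposition. We may replace $f$ by $\Pi_{N_*}f$, so that only finitely many Gaussians occur. Constants $C$ may depend on $R$ and the fixed parameters. They never depend on $N_*$, $j$, $\eta$ or the sample.

### Step 1. The bootstrap hypothesis

Let $\mathcal B_k$ be the set of operators on $P_kL^2$ given by finite sums

$$\sum_\mu c_\mu2^{-(k+1)|\mu|}Z^\mu,\qquad c_\mu\in\mathbb R,\quad\sum_\mu|c_\mu|\le1.$$

The empty word is allowed, so $\mathrm{Id}\in\mathcal B_k$. Let $\mathcal B$ be the set of block-diagonal operators whose $k$-th block lies in $\mathcal B_k$ for every $k$. Define $\mathcal B_k^J$ and $\mathcal B^J$ in the same way, using only words of length at most $J$. Let $\Lambda=\sum_k2^{\beta k}P_k$.

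By (6), for $\zeta\in\mathcal B$ and $v\in\{\zeta f,\Lambda\zeta f\}$,

$$\|v\|_{H^\sigma}\le C\mathcal R(f),\qquad\|U(t)\Pi_Nv\|_\infty\le\mathcal R(f)\quad(|t|\le1). \tag{11}$$

For $t\in[0,1]$, let $\mathcal G_t$ be the set of $f\in E_{N_*}$ such that $\mathcal R(f)\le R$ and

$$\big\|D^n\Phi^N_{t_1}(\zeta_0f)[\Lambda\zeta_1f,\dots,\Lambda\zeta_nf]\big\|_\infty\le R+1 \tag{12}$$

for all $t_1\in[0,t]$, $N\le N_*$, $0\le n\le m$ and $\zeta_0,\dots,\zeta_n\in\mathcal B$. These sets are closed and decrease with $t$. By (11), $\mathcal G_0=\{\mathcal R\le R\}$.

Call $\pi=(t,t',N,n,\zeta_0,\dots,\zeta_n)$ a *parameter* if $t,t'\in[0,1]$, $N\le N_*$, $0\le n\le m$ and $\zeta_i\in\mathcal B$. We call $t$ the *time* of $\pi$. Put

$$X_\pi(f)=U(t')\,D^n\Psi_t^N(\zeta_0f)[\Lambda\zeta_1f,\dots,\Lambda\zeta_nf].$$

Steps 2–5 prove the following claim.

**Claim.** *There is $K\geq 1$, independent of $N_*$, such that outside an event of probability at most $\eta$,*

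$$\|X_\pi(f)\|_{\mathcal C^{\gamma_1}}\le K\quad\text{for every parameter }\pi\text{ whose time }t\text{ satisfies }f\in\mathcal G_t. \tag{13}$$

### Step 2. Energy estimates

Let $f\in\mathcal G_t$, $N\le N_*$, $n\le2m$ and $\zeta_i\in\mathcal B$. For $I\subset\{1,\dots,n\}$ and $0\le t_1\le t$ put

$$w_I(t_1)=D^{|I|}\Phi^N_{t_1}(\zeta_0f)\big[(\Lambda\zeta_if)_{i\in I}\big].$$

The vector $W=(w_I)_I$ solves a system of the form (4). Its datum has components $\zeta_0f$ for $I=\emptyset$, $\Lambda\zeta_if$ for $I=\{i\}$, and $0$ otherwise. Its nonlinearity is $\mathbf F_\emptyset(W)=F(w_\emptyset)$ and

$$\mathbf F_I(W)=\sum_{\{I_1,\dots,I_k\}\text{ partition of }I}D^kF(w_\emptyset)[w_{I_1},\dots,w_{I_k}].$$

Since $n\le2m$, each partition has at most one part with more than $m$ elements. Estimate a largest part in $L^2$, and the others in $L^\infty$ using (12). This gives $\|\mathbf F(W)\|_2\le C\|W\|_2$. Gronwall's inequality and (11) yield

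$$\big\|D^n\Psi_t^N(\zeta_0f)[\Lambda\zeta_1f,\dots,\Lambda\zeta_nf]\big\|_2\le C\qquad(f\in\mathcal G_t,\ n\le2m). \tag{14}$$

If $n\le m$, then all components of $W$ are bounded, so Lemma 5 applies with $\varsigma=\sigma$. In particular,

$$\|P_jX_\pi(f)\|_2\le C2^{-\sigma j}\qquad(f\in\mathcal G_t). \tag{15}$$

### Step 3. Reduction to finitely many parameters

Fix $j\ge0$ and put

$$\ell=\lceil\beta j/\nu\rceil,\qquad J=\lceil\kappa(1+d/2)/\sigma\rceil(j+1).$$

Then

$$2^{\nu\ell}\le C2^{\beta j},\qquad J\le C2^\ell,\qquad2^{-\beta\ell r}+2^{-\sigma J/\kappa}\le 2\cdot2^{-(1+d/2)j}. \tag{16}$$

Measure operators on $P_kL^2$ in the operator norm associated with $\|\cdot\|_\infty$. By (6), deleting the words longer than $J$ changes an element of $\mathcal B_k$ by at most $2^{-J}$.

By the commutation relations, each word of length at most $J$ is a real combination of ordered monomials $Z_1^{a_1}\cdots Z_\nu^{a_\nu}$ of degree at most $J$. So $\mathcal B_k^J$ lies in the unit ball of a real space of dimension at most $(J+1)^\nu$. It therefore contains a $2^{-J}$-net with at most $(3\cdot2^J)^{(J+1)^\nu}$ points.

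Use these nets on the blocks $k\le J$, and the zero operator on the blocks $k>J$. We obtain a set $\mathcal N\subset\mathcal B^J$ with $\log\#\mathcal N\le CJ^{\nu+2}$. For each $\zeta\in\mathcal B$ there is $\tilde\zeta\in\mathcal N$ with

$$\|(\zeta-\tilde\zeta)f\|_\infty+\|\Lambda(\zeta-\tilde\zeta)f\|_\infty\le C2^{-\sigma J}\mathcal R(f).$$

Let $\mathcal P_j$ be the set of parameters with $t,t'\in2^{-J}\mathbb Z$, $N\le2^J$ and $\zeta_i\in\mathcal N$. Then

$$\log\#\mathcal P_j\le C(j+2)^{\nu+2}. \tag{17}$$

Given a parameter $\pi$, define $\tilde\pi\in\mathcal P_j$ by rounding $t$ and $t'$ down, replacing $N$ by $\min(N,2^J)$, and replacing each $\zeta_i$ by $\tilde\zeta_i$. If $f\in\mathcal G_t$, then $f\in\mathcal G_{\tilde t}$. Lemma 5, applied to the systems of Step 2, together with (7) gives

$$\|X_\pi(f)-X_{\tilde\pi}(f)\|_2\le C2^{-\sigma J/\kappa}.$$

By (5) and (16),

$$\|P_j(X_\pi(f)-X_{\tilde\pi}(f))\|_\infty\le C2^{-j}\qquad(f\in\mathcal G_t). \tag{18}$$

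### Step 4. Polynomial approximation

Write $f=a+b$ with $a=\Pi_{2^\ell}f$. By (H2), $a$ and $b$ are independent, and $b$ has a $G$-invariant law. Fix $a$. For $\pi\in\mathcal P_j$ define

$$Q_\pi(b)=\sum_{k=0}^{r-1}\frac1{k!}\,U(t')D^{n+k}\Psi_t^N(\zeta_0a)\big[\Lambda\zeta_1(a+b),\dots,\Lambda\zeta_n(a+b),\underbrace{\zeta_0b,\dots,\zeta_0b}_{k}\big].$$

This is a polynomial in $b$ of degree at most $L:=m+r$. We show that if $a+b\in\mathcal G_t$, then

$$\|X_\pi(a+b)-Q_\pi(b)\|_2\le C2^{-\beta\ell r}, \tag{19}$$

$$\|(\mathsf Z^\mu Q_\pi)(b)\|_2\le C2^{\ell r}\qquad(|\mu|\le r). \tag{20}$$

*Proof of (19).* Apply Taylor's formula on $[0,1]$ to

$$\theta\mapsto U(t')D^n\Psi_t^N(\zeta_0(a+\theta b))[\Lambda\zeta_1f,\dots,\Lambda\zeta_nf].$$

Its value at $1$ is $X_\pi(f)$. Its Taylor polynomial of degree $r-1$ at $0$, evaluated at $1$, is $Q_\pi(b)$.

We have $\zeta_0(a+\theta b)=\zeta^\theta f$ for some $\zeta^\theta\in\mathcal B$. Also $\zeta_0b=2^{-\beta\ell}\Lambda\zeta f$, where

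$$\zeta=2^{\beta\ell}\Lambda^{-1}\zeta_0(1-\Pi_{2^\ell})\in\mathcal B.$$

Since $n+r\le2m$, estimate (14) bounds the $r$-th derivative in $\theta$ by $C2^{-\beta\ell r}$ in $L^2$. This proves (19).

*Proof of (20).* Call a polynomial *elementary of order $k$* if it has the form

$$Y(b)=U(t')D^k\Psi_t^N(\zeta_0a)\big[\big(\Lambda(\zeta_i'a+\zeta_i''b)\big)_{i=1}^k\big],\qquad\zeta_i'\in\mathcal B,\quad\zeta_i''\in\mathcal B^J.$$

Since $a$ and $b$ occupy different blocks, each $\zeta_i'a+\zeta_i''b$ equals $\zeta f$ for some $\zeta\in\mathcal B$. By (14), $\|Y(b)\|_2\le C$ whenever $k\le2m$ and $a+b\in\mathcal G_t$.

Since $\Lambda^{-1}\zeta_0\in\mathcal B^J$, the polynomial $Q_\pi$ is a combination of $r$ elementary polynomials of order at most $m+r$, with coefficients at most $1$.

Because $\Psi^N_t$, $U(t')$ and $\Lambda$ commute with $G$,

$$Y^h(b)=U(t')D^k\Psi_t^N(\tau_h\zeta_0a)\big[\big(\Lambda(\tau_h\zeta_i'a+\tau_h\zeta_i''\tau_h^{-1}b)\big)_{i=1}^k\big].$$

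Let $k<2m$, and differentiate at the identity in the direction of one generator $Z$. We get $k+1$ terms. In one, there is a new argument $Z\zeta_0a$. In each of the others, one pair $(\zeta_i',\zeta_i'')$ is replaced by $(Z\zeta_i',[Z,\zeta_i''])$.

For $\zeta'\in\mathcal B$ and $\zeta''\in\mathcal B^J$ we have

$$Z\zeta'\Pi_{2^\ell}\in2^{\ell+1}\mathcal B,\qquad[Z,\zeta'']\in CJ\,\mathcal B^J.$$

The first inclusion is immediate from the definition. The second holds because the commutator of $Z$ with a word of length $n'\le J$ is a real combination of words of length $n'$, with coefficients of total size at most $Cn'$. On a torus this commutator vanishes.

Now $J\le C2^\ell$ and $\Lambda^{-1}\mathcal B\subset\mathcal B$. So $\mathsf ZY$ is a combination of elementary polynomials of order at most $k+1$, with coefficients of total size at most $C2^\ell$. After at most $r$ differentiations the order is at most $m+2r=2m$. This proves (20).

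### Step 5. From $L^2$ to $L^\infty$

Keep $a$ fixed, so that probabilities and expectations refer to $b$. Put $\delta=\delta_j=\frac{\eta}{2(j+2)^2}$. Call a time $t\in2^{-J}\mathbb Z\cap[0,1]$ *admissible* if

$$\mathbb P(a+b\in\mathcal G_t)\ge\delta.$$

The sets $\mathcal G_t$ are nested. So the union of the $\mathcal G_t$ over the inadmissible grid times is either empty or one of these sets. Hence

$$\mathbb P(a+b\in\mathcal G_t\text{ for some inadmissible grid time }t)<\delta. \tag{21}$$

Let $\pi\in\mathcal P_j$ have an admissible time. By (15), (16) and (19), the bound $\|P_jQ_\pi(b)\|_2\le C2^{-\sigma j}$ holds with probability at least $\delta$. So does (20). Also $\mathsf Z^\mu(P_jQ_\pi)=P_j\mathsf Z^\mu Q_\pi$. The Carbery–Wright inequality (9) therefore gives

$$[\![P_jQ_\pi]\!]\le C\delta^{-L}2^{-\sigma j},\qquad[\![\mathsf Z^\mu(P_jQ_\pi)]\!]\le C\delta^{-L}2^{\ell r}\quad(|\mu|\le r).$$

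Apply Lemma 8 with $\lambda=4^\ell$, and use (16):

$$\sup_y\big(\mathbb E|P_jQ_\pi(b)(y)|^2\big)^{1/2}\le C\delta^{-L}2^{\nu\ell}\big(2^{-\sigma j}+2^{-\ell r}\big)\le C\delta^{-L}2^{(\beta-\sigma)j}.$$

By (17), Lemma 6 applies to this family of polynomials with $q=C(j+2)^{\nu+2}$. By Markov's inequality, outside an event of probability at most $\delta$,

$$\|P_jQ_\pi(b)\|_\infty\le C\delta^{-L-1}(j+2)^C2^{(\beta-\sigma)j}$$

for all $\pi\in\mathcal P_j$ with admissible time.

On $\mathcal G_t$, estimates (5), (16) and (19) give $\|P_j(X_\pi-Q_\pi)\|_\infty\le C2^{-j}$. Combine this with (21), integrate in $a$, and use (18) to pass from $\mathcal P_j$ to all parameters. We find that, outside an event of probability at most $2\delta_j$,

$$\|P_jX_\pi(f)\|_\infty\le C\delta_j^{-L-1}(j+2)^C2^{(\beta-\sigma)j}$$

for every parameter $\pi$ with $f\in\mathcal G_t$.

Finally, $\sum_j2\delta_j<\eta$ and $\gamma_1+\beta-\sigma=-\beta$. Multiplying by $2^{\gamma_1j}$ and summing over $j$ proves the Claim, with $K=C\eta^{-L-1}$.

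### Step 6. Closing the bootstrap

Put $T=1/(2K)$. Let $f$ satisfy (13) and $\mathcal R(f)\le R$, so that $f\in\mathcal G_0$.

Let $w(t)=D^n\Phi_t^N(\zeta_0f)[\Lambda\zeta_1f,\dots,\Lambda\zeta_nf]$ be any of the functions in (12). Then

$$w(t)=U(t)w(0)-i\int_0^tX_{(t_1,\,t-t_1,\,N,\,n,\,\zeta_0,\dots,\zeta_n)}(f)\,dt_1. \tag{22}$$

By (11), $\|U(t)w(0)\|_\infty\le R$. There is also a crude bound $\|X_\pi(f)\|_\infty\le C_*$ for all parameters $\pi$, where $C_*$ may depend on $N_*$. It follows from (5) and the bounds on the derivatives of $\Psi_t^N$.

Suppose $f\in\mathcal G_{t_0}$ with $t_0<T$. For $t_0\le t\le\min(T,t_0+\frac1{2C_*})$, (13) and (22) give

$$\|w(t)\|_\infty\le R+Kt_0+C_*(t-t_0)\le R+1.$$

Thus $f\in\mathcal G_t$ for all such $t$. After finitely many steps, $f\in\mathcal G_T$.

Now take $n=0$ and $\zeta_0=\mathrm{Id}$ in (12), (13) and (22). This gives (10) and proves Proposition 9. ∎

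## 5. Proofs of Theorems 4, 1 and 3

**Proof of Theorem 4.** Fix $R$ and $\eta$. The event on which the implication in Proposition 9 fails increases with $N_*$. So, with probability at least $\mathbb P(\mathcal R(f)\le R)-\eta$, we have $\mathcal R(f)\le R$ and (10) holds for all $N$. We work on this event.

The functions $u_N(t)=\Phi_t^N(f)$ are bounded by $R+1$ on $[0,T]$. They therefore solve (4) with the original nonlinearity. By (10) they are bounded in $C([0,T];\mathcal C^{\gamma_1})$. By Lemma 5 they are Cauchy in $C([0,T];L^2)$.

For every $j$, (5) gives

$$\|v\|_{\mathcal C^\gamma}\le C2^{(\gamma+d/2)j}\|v\|_2+2^{-\beta j}\|v\|_{\mathcal C^{\gamma_1}}.$$

Hence $u_N$ converges in $C([0,T];\mathcal C^\gamma)$, and so does $U(t)\Pi_Nf$. The limit $u$ solves (4) with $N=\infty$, and $\|u(t)-U(t)f\|_{\mathcal C^\gamma}\le Kt$.

Lemma 5 with $\varsigma=s$ shows that $F(u)\in L^\infty([0,T];H^s)$. Duhamel's formula then gives $u\in C([0,T];H^s)$. Uniqueness of bounded solutions follows from Gronwall's inequality in $L^2$.

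Let $R\to\infty$ and $\eta\to0$, and use Lemma 7. This proves the theorem for positive times. For negative times, replace $(A,F)$ by $(-A,-F)$. ∎

**Proof of Theorem 1.** Take $d'=0$ and $A=-\Delta$.

If $c_k$ depends only on $\lambda_k$, let $G$ be the identity component of the isometry group. It acts unitarily on each eigenspace, so it preserves the law of $f$.

On a flat torus, let $G$ be the group of translations. A translation multiplies each $g_k$ by a complex number of modulus one, which again preserves the law.

In both cases Theorem 4 applies. ∎

**Proof of Theorem 3.** Take $M=G=(\mathbb R/2\pi\mathbb Z)^d$ and $d'=d$. Let $A=-(\nabla_y+\nabla_x)^2$, which has symbol $|k+\xi|^2$. Then (H1) holds with $\kappa=2$. Put

$$\phi_k(y,x)=e^{ik\cdot(y-x)}\,\big(\psi(-i\nabla-k)\phi\big)(x),\qquad\mathbf f=\sum_kg_k\phi_k.$$

The Fourier support of $\phi_k$ in $x$ lies in $\operatorname{supp}\psi$. Hence

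$$\sum_k\|\phi_k\|_{H^s}^2\le C\sum_k\langle k\rangle^{2s}\|\psi(-i\nabla-k)\phi\|_{L^2(\mathbb R^d)}^2\le C\|\phi\|_{H^s(\mathbb R^d)}^2.$$

The law of $\mathbf f$ is invariant under translations in $y$, so (H2) holds. Theorem 4 gives a solution $V(t,y,x)$ with datum $\mathbf f$.

We now restrict to the diagonal. For $v=\sum_kv_k(x)e^{ik\cdot y}$, put $\mathcal Tv=\sum_kv_k(x)e^{ik\cdot x}$. By Cauchy–Schwarz,

$$|\widehat{\mathcal Tv}(\xi)|^2\le C\sum_k\langle\xi-k\rangle^{2(d+1)}|\hat v_k(\xi-k)|^2.$$

Since $\langle\xi\rangle^2\le2(1+|k|^2+|\xi-k|^2)$, the map $\mathcal T$ is bounded from $L^2$ to $L^2(\mathbb R^d)$ and from $H^s$ to $H^s(\mathbb R^d)$. On the Fourier side one checks that $\mathcal TU(t)=e^{it\Delta}\mathcal T$. Also $\mathcal T\mathbf f=f$.

If $v\in C(M;\mathcal A)$, approximation by Fejér means shows that $\mathcal Tv(x)=v(x,x)$. Therefore $\mathcal TF(v)=F(\mathcal Tv)$. Since $\mathcal A\subset C_b^1(\mathbb R^d)$, it also follows that $\|\mathcal Tv\|_{C_b^\gamma(\mathbb R^d)}\le C\|v\|_{\mathcal C^\gamma}$.

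Thus $u=\mathcal TV$ solves (1) and has the stated properties. Uniqueness follows from Gronwall's inequality in $L^2(\mathbb R^d)$. ∎

## 6. Proof of Theorem 2

Put $\omega(t)=t^{\alpha/2}\sqrt{\log(1/t)}$ and $Y_t=e^{it\Delta}f-f$. By (3), $\|u(t)-f-Y_t\|_\infty=O(|t|)$, which is $o(\omega(|t|))$. So it suffices to prove the limit for $Y_t$. We treat $t>0$, the other sign being identical. We use the Sudakov–Fernique and Gaussian concentration inequalities [AT, Ch. 2].

**Increments.** Let $S_j'=S_j(P_jf)+4^{-j}S_j(\Delta P_jf)$. For $t,t'\in[0,1]$,

$$\|P_j(Y_t-Y_{t'})\|_\infty\le2\min(1,4^j|t-t'|)S_j',\qquad\|S_j'\|_{L^{j+2}(\Omega)}\le C\sqrt{j+2}\,2^{-\alpha j}. \tag{23}$$

The second bound follows from Lemma 7 and Weyl's law.

By Markov's inequality and Borel–Cantelli, almost surely $S_j'\le3C\sqrt{j+2}\,2^{-\alpha j}$ for all large $j$. Summing in $j$, we find a deterministic $C_1$ such that, almost surely,

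$$\|Y_t-Y_{t'}\|_\infty\le C_1\omega(|t-t'|)\quad\text{whenever }|t-t'|\text{ is small enough}. \tag{24}$$

**The mean.** We show that

$$\lim_{t\to0}\frac{\mathbb E\|Y_t\|_\infty}{\omega(t)}=\sqrt{d\,\mathcal I/2}. \tag{25}$$

Fix a small $\varepsilon>0$. Let $Y'=\sum b_kg_ke_k$ be the sum of the blocks $P_jY_t$ with $\varepsilon\le2^jt^{1/2}\le1/\varepsilon$. By (23), for small $t$,

$$\mathbb E\|Y_t-Y'\|_\infty\le C(\varepsilon^\alpha+\varepsilon^{2-\alpha})\,\omega(t).$$

By homogeneity, $v^2=\mathbb E|Y'(y)|^2$ does not depend on $y$. By Weyl's law, as $t\to0$,

$$v^2=\sum|b_k|^2=t^\alpha\big(\mathcal I+O(\varepsilon^{2\alpha}+\varepsilon^{4-2\alpha})+o(1)\big).$$

So (25) follows, on letting $\varepsilon\to0$, once we show for fixed $\varepsilon$ that

$$\mathbb E\|Y'\|_\infty=(1+o(1))\,v\sqrt{\tfrac d2\log(1/t)}. \tag{26}$$

Put $\theta=1/\log(1/t)$. For the upper bound, take a $\theta t^{1/2}$-net of $M$ with $n=t^{-d/2+o(1)}$ points. By Bernstein's inequality, $\|Y'\|_\infty$ is at most $1+o(1)$ times the maximum of $|Y'|$ over the net. Since $\mathbb P(|Y'(y)|>\lambda v)=e^{-\lambda^2}$, this maximum has mean at most $v\sqrt{1+\log n}$.

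For the lower bound, let $\Gamma(y,y')=\mathbb E\,Y'(y)\overline{Y'(y')}$. Then

$$\int|\Gamma(y,y')|^2\,dy'=\sum|b_k|^4|e_k(y)|^2\le v^2\max_k|b_k|^2\le C_\varepsilon t^{d/2}v^4.$$

So for each $y$, the set $\{y':|\Gamma(y,y')|>\theta v^2\}$ has measure at most $C_\varepsilon t^{d/2}\theta^{-2}$. We can therefore choose, one at a time, $n=t^{-d/2+o(1)}$ points $y_i$ with $|\Gamma(y_i,y_{i'})|\le\theta v^2$ for $i\ne i'$. For these points,

$$\mathbb E\big(\operatorname{Re}Y'(y_i)-\operatorname{Re}Y'(y_{i'})\big)^2\ge(1-\theta)v^2.$$

Compare with independent real Gaussians of variance $(1-\theta)v^2/2$. The Sudakov–Fernique inequality gives $\mathbb E\|Y'\|_\infty\ge(1-o(1))\,v\sqrt{\log n}$. This proves (26), and hence (25).

**The almost sure limit.** The pointwise variance of $Y_t$ is at most $Ct^\alpha$. By Gaussian concentration, for every $\varepsilon>0$,

$$\mathbb P\Big(\big|\|Y_t\|_\infty-\mathbb E\|Y_t\|_\infty\big|>\varepsilon\,\omega(t)\Big)\le2t^{c\varepsilon^2}.$$

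By Borel–Cantelli and (25), almost surely the asserted limit holds along $t=\vartheta^n$ for every rational $\vartheta\in(0,1)$.

For $\vartheta^{n+1}\le t\le\vartheta^n$, (24) gives

$$\|Y_t-Y_{\vartheta^n}\|_\infty\le\big(C_1(1-\vartheta)^{\alpha/2}+o(1)\big)\,\omega(\vartheta^n).$$

Also $\vartheta^{\alpha/2}\le\omega(t)/\omega(\vartheta^n)\le1$ for large $n$. Letting $\vartheta\uparrow1$ completes the proof. ∎
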